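\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\bH}{\mathbf H}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Schr\"odinger flows near large harmonic maps]
{On the stability of large harmonic maps under Schr\"odinger map flows on hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Schr\"odinger map flow, hyperbolic spaces, harmonic maps, stability, embedded eigenvalues}

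\begin{document}

\begin{abstract}
Is a harmonic map of arbitrary size, from hyperbolic space to a non-positively curved K\"ahler manifold, asymptotically stable under the Schr\"odinger map flow? This was known for holomorphic and anti-holomorphic maps between surfaces. We show that the answer is yes generically and no in general. For domains and real analytic targets of any dimension, stability and scattering hold for an open dense set of H\"older boundary values, whose complement meets each line through a constant in a locally finite set. On the other hand, we construct a negatively pinched K\"ahler manifold and a finite energy harmonic map from $\HH^2$ into it which is a limit of time-periodic solutions.
\end{abstract}
\maketitle

\section{Introduction}

Let $(\HH^d,h)$, $d\ge2$, be the hyperbolic space and $(\cN,J,g)$ a K\"ahler manifold of complex dimension $n$. We consider the Schr\"odinger map flow
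\begin{align}\label{SL}
\begin{cases}
u_t=J(u)\tau(u),\\
u|_{t=0}=u_0,
\end{cases}
\end{align}
for $u:\RR\times\HH^d\to\cN$, where $\tau(u)=\operatorname{tr}_h\nabla du$ is the tension field. Its stationary solutions are the harmonic maps.

On Euclidean domains, small data in the critical space give global solutions \cite{BIKT,Li2}, and the equivariant dynamics near harmonic maps ranges from asymptotic stability \cite{GKT} to blow-up \cite{MRR}. Hyperbolic domains carry many more harmonic maps, because one may prescribe boundary values at infinity. Their stability was first studied for equivariant wave maps by Lawrie-Oh-Shahshahani \cite{LOS}. For (\ref{SL}), Lawrie-L\"uhrmann-Oh-Shahshahani \cite{LLOS1,LLOS2} treated equivariant harmonic maps from $\HH^2$ to $\HH^2$ or $\mathbb S^2$ under a linear stability condition. Li \cite{Li} removed the symmetry. He proved asymptotic stability in $H^{2+2\delta}$, with scattering in $H^1$, for holomorphic and anti-holomorphic maps from $\HH^2$ to non-positively curved surfaces, and for small harmonic maps into K\"ahler manifolds.

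In these works on (\ref{SL}) every large map is holomorphic or anti-holomorphic, so that the linearized flow has a self-adjoint generator. Such maps have infinite codimension among harmonic maps. This paper deals with general harmonic maps.

We use the Poincar\'e ball model with center $o$, and put $r=\dist(\cdot,o)$. A harmonic map $Q:\HH^d\to\cN$ is called \emph{admissible} if its image is relatively compact and
\begin{align}\label{adm}
|dQ|\le Ce^{-\alpha r}\quad\text{for some }\alpha\in(0,1).
\end{align}
A neighborhood of the closure of the image is embedded isometrically in $\RR^N$, and differences of maps are taken there.

\begin{Definition}
$Q$ is \emph{asymptotically stable in $H^s$} if there is $\epsilon_*>0$ with the following property. If $\|u_0-Q\|_{H^s}\le\epsilon_*$, then (\ref{SL}) has a unique global solution with $u-Q\in C(\RR;H^s)$, it satisfies $\sup_t\|u(t)-Q\|_{H^s}\lesssim\|u_0-Q\|_{H^s}$, and there are $f_\pm\in H^s(\HH^d;\CC^N)$ such that
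\begin{align}
&\lim_{t\to\pm\infty}\|u(t)-Q\|_{W^{1,\infty}}=0,\label{conv}\\
&\lim_{t\to\pm\infty}\|u(t)-Q-\Re(e^{it\Delta}f_\pm)\|_{H^s}=0.\label{scat}
\end{align}
\end{Definition}

If $\cN$ is complete, simply connected and non-positively curved, we identify it with $\RR^{2n}$ by normal coordinates at an arbitrary point. Each $\varphi\in C^\alpha(\mathbb S^{d-1};\RR^{2n})$ is then the boundary value of a unique harmonic map $Q_\varphi$, which is admissible (Lemma \ref{Dir}). Our main result is that almost all of these maps are stable.

\begin{Theorem}\label{T1}
Let $d\ge2$, $0<\alpha<1$, and let $\cN$ be a complete, simply connected, real analytic K\"ahler manifold with non-positive sectional curvatures. There is a closed nowhere dense set $\cE\subset C^\alpha(\mathbb S^{d-1};\cN)$ with the following properties.
\begin{itemize}
\item[(i)] If $\varphi\notin\cE$, then $Q_\varphi$ is asymptotically stable in $H^s$ for every $s>\frac d2+1$.
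\item[(ii)] A real analytic curve in $C^\alpha(\mathbb S^{d-1};\cN)$ either lies in $\cE$, or meets $\cE$ for a locally finite set of parameters. Constants do not belong to $\cE$.
\end{itemize}
In particular, for every $\varphi$, the map $Q_{\lambda\varphi}$ is asymptotically stable for all $\lambda\in\RR$ outside a locally finite set.
\end{Theorem}

\begin{Remark}
The theorem applies to $\cN=\HH^2$ and to all Hermitian symmetric spaces of noncompact type. No smallness, symmetry, holomorphicity or finiteness of the energy is required.
\end{Remark}

Among holomorphic maps there are no exceptions, and less is needed from the target.

\begin{Theorem}\label{T2}
Let $\cN$ be a smooth K\"ahler manifold with non-positive holomorphic bisectional curvature. Every admissible holomorphic or anti-holomorphic map $Q:\HH^2\to\cN$ is asymptotically stable in $H^s$ for every $s>2$.
\end{Theorem}

\begin{Remark}
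Theorem 1.1 of \cite{Li} is stated for maps with relatively compact image, but its proof uses the bound $|dQ|\lesssim e^{-r}$ (Lemma 10.1 there). This bound does not follow from the condition on the image, as $Q(z)=\frac12(1-z)^{1/2}$ shows, so we regard it as a hypothesis. Theorem \ref{T2} extends that result to targets of any dimension and to any rate $\alpha>0$, and it improves scattering from $H^1$ to $H^s$. It covers maps of infinite energy, such as $c\sum_k2^{-k/4}z^{2^k}$.
\end{Remark}

One would like to remove the exceptional set altogether. For smooth targets this is impossible.

\begin{Theorem}\label{T3}
There exist a complete, simply connected, smooth K\"ahler manifold $\cN$ of complex dimension $4$, with sectional curvatures between two negative constants, and a harmonic map $Q:\HH^2\to\cN$, smooth on the closed disk, with the following property. There are time-periodic solutions $u_\epsilon$ of (\ref{SL}), $0<\epsilon<\epsilon_0$, such that
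\[
\lim_{\epsilon\to0}\sup_t\|u_\epsilon(t)-Q\|_{H^k}=0\quad\text{for every }k,
\]
while $\dist(u_\epsilon(t,x),Q(x))$ is independent of $t$ and not identically zero. Thus both (\ref{conv}) and (\ref{scat}) fail.
\end{Theorem}

\begin{Remark}
The metric in Theorem \ref{T3} is not analytic. For smooth targets our proof of Theorem \ref{T1} still gives a closed set $\cE$ satisfying (i), but not that $\cE$ is nowhere dense. We do not know whether $\cE$ is empty for $\cN=\HH^2$. For $d=2$ our condition $s>2$ is that of \cite{Li}, and we do not claim that it is optimal.
\end{Remark}

\subsection{Outline of proof}
The linearization of (\ref{SL}) at $Q$ is $\xi_t=-J\bH\xi$, where
\[
\bH=\nabla^*\nabla+V,\qquad V\xi=-h^{jk}\mathbf R(\xi,\partial_jQ)\partial_kQ
\]
is the Jacobi operator. We call $Q$ \emph{exceptional} if the complexification of $J\bH$ has an eigenvalue in $L^2$. In Section 3 we prove the following criterion.

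\begin{Proposition}\label{crit}
An admissible harmonic map with $V\ge0$ which is not exceptional is asymptotically stable in $H^s$ for all $s>\frac d2+1$.
\end{Proposition}

Section 4 shows that exceptional maps are rare, which gives Theorem \ref{T1}. The linear results used in these two sections are stated in Section 2 and proved in Sections 5--7 and Appendix A. Theorem \ref{T2} is proved in Section 5, and Theorem \ref{T3} in Section 8.

\subsection{Main ideas and main linear estimates}
When $V$ does not commute with $J$, the operator $J\bH$ is a non-self-adjoint matrix Schr\"odinger operator. The sign of $V$ rules out every spectral obstruction except eigenvalues embedded in the continuous spectrum. Excluding those is a well-known difficulty for solitons; see \cite{CPV,CGP}. Generic absence is usually obtained from the Fermi golden rule by perturbing the potential freely \cite{AHS}, whereas here only boundary values can be varied. We use instead the Puiseux expansion of resonances, as in Howland \cite{How}. Since $\bH>0$, no eigenvalue can become unstable, and this forces a branch of embedded eigenvalues to continue along the whole analytic curve. It would then reach a constant map, which has no eigenvalues.

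For the nonlinear problem we replace the caloric gauge of \cite{LLOS2,Li} by holomorphic normal coordinates along $Q$. We recover the lost derivative by local smoothing, following the scheme of Kenig-Ponce-Vega \cite{KPV}. In place of a maximal function estimate we use a smoothing estimate in which the center of the weight may jump after each time step $2^{-k}$, at the cost of a factor $2^{\delta k}$ with $\delta$ arbitrarily small.

The solutions in Theorem \ref{T3} rotate under isometries of the target, like those of Ding-Yin \cite{DY}. We choose the solutions first and then solve for the K\"ahler potential. This reversal is borrowed from Tao's blow-up constructions \cite{Tao}. The main point is to keep the curvature negative.

\medskip
\noindent{\bf Notations.} Put $\rho=\frac{d-1}2$ and $\Lambda=(1-\Delta)^{1/2}$. Norms and brackets without subscripts are those of $L^2$. The curvature tensor $\mathbf R$ of $\cN$ is normalized so that $g(\mathbf R(X,Y)Y,X)$ is the sectional curvature for orthonormal $X,Y$. Implicit constants may depend on $Q$ and on Sobolev exponents.

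\section{Preliminaries on Sobolev inequalities and moving frames}

\subsection{Sobolev inequalities}
Let $\beta=\alpha/4$. For $y\in\HH^d$ set
\[
\varrho_y=\log\cosh\dist(\cdot,y),\qquad w_y=e^{-\beta\varrho_y},\qquad w=w_o.
\]
Then $w^4\sim e^{-\alpha r}$, $|d\varrho_y|<1$, and
\begin{align}\label{hess}
\nabla^2\varrho_y=h-d\varrho_y\otimes d\varrho_y .
\end{align}
Hence all derivatives of $\varrho_y$ are bounded. Fix a maximal $1$-separated set $\{y_j\}$ containing $o$, and write $w_j=w_{y_j}$. Let $\chi_j$ be a partition of unity subordinate to $B(y_j,2)$, and let $\tilde\chi_j\in C_c^\infty(B(y_j,3))$ equal $1$ on $B(y_j,2)$, all with uniformly bounded derivatives. For $\sigma\ge0$,
\begin{align}\label{loc}
\|f\|_{H^\sigma}^2\sim\sum_j\|\chi_jf\|_{H^\sigma}^2\sim\sum_j\|\tilde\chi_jf\|_{H^\sigma}^2,
\end{align}
and the localized norms are equivalent to Euclidean ones \cite[Ch.~7]{Tr}. So Moser's estimate carries over to $\HH^d$: if $G(x,U)$ has bounded derivatives and vanishes to order $l\ge1$ at $U=0$, then
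\begin{align}\label{moser}
\|G(x,U)\|_{H^\sigma}\lesssim\|U\|_{L^\infty}^{l-1}\|U\|_{H^\sigma}\qquad\text{for }\|U\|_{L^\infty}\le1 .
\end{align}

\begin{Lemma}\label{wt}
For $\sigma\ge0$ we have $\|w_y^{\pm1}f\|_{H^\sigma}\sim\|w_y^{\pm1}\Lambda^\sigma f\|$, uniformly in $y$.
\end{Lemma}
\begin{proof}
The operator $P=w_y^{\pm1}(1-\Delta)w_y^{\mp1}$ satisfies $\Re\langle Pf,f\rangle\ge\|\nabla f\|^2+\frac12\|f\|^2$. It is invertible and m-accretive, with $D(P^k)=H^{2k}$. By Kato's theorem \cite{Ka2}, the domains of its powers form a complex interpolation scale. Thus $P^{\sigma/2}=w_y^{\pm1}\Lambda^\sigma w_y^{\mp1}$ is an isomorphism from $H^\sigma$ to $L^2$.
\end{proof}

\subsection{Moving frames}
Let $Q$ be admissible. By (\ref{adm}) it extends to a $C^\alpha$ map of the closed ball. Interior elliptic estimates give $|\nabla^kQ|\lesssim w^4$ for $k\ge1$.

Take a continuous unitary frame of $Q^*T\cN$ over the closed ball. Approximate it in $\RR^N$ by polynomials, project to $T_{Q(x)}\cN$, and orthonormalize. This gives a unitary frame $e(x):\CC^n\to T_{Q(x)}\cN$ which is a smooth function of $(x,Q(x))$. In this frame
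\[
\bH=-\Delta_A+V=-\Delta+W,\qquad -\Delta_A=D^*D,\qquad D=\nabla+A .
\]
Here $A$ is skew-Hermitian, while $V$ is symmetric and only real-linear. The operator $W$ is symmetric of first order. Its coefficients and the curvature $\Omega$ of $D$ are $O(w^4)$, together with all their derivatives.

\begin{Lemma}\label{red}
There is a parametrization $u=\Psi(x,v)$, $v\in\CC^n$, of a uniform neighborhood of $Q(x)$, with $\Psi(x,0)=Q(x)$ and $\partial_v\Psi(x,0)=e(x)$, in which (\ref{SL}) becomes
\begin{align}\label{veq}
iv_t-\bH v=F(v):=w^4G_2(x,v,\nabla v)+G_3(x,v,\nabla v).
\end{align}
For small $(v,\nabla v)$, each $G_l$ has bounded derivatives and vanishes to order $l$ at $(v,\nabla v)=0$.
\end{Lemma}
\begin{proof}
Take holomorphic charts $\psi_k$ of $\cN$ and a subordinate partition of unity $\eta_k$. For $q$ near $p$ put
\[
\Theta_p(q)=\sum_k\eta_k(p)\,d\psi_k(p)^{-1}\big(\psi_k(q)-\psi_k(p)\big)\in T_p\cN .
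\]
This is smooth in $p$ and holomorphic in $q$, and $d\Theta_p(p)=\mathrm{id}$. Since $\cN$ is K\"ahler, $\nabla d\Theta_p(p)$ is complex bilinear. After subtracting $\frac12\nabla d\Theta_p(p)(\Theta_p,\Theta_p)$ from $\Theta_p$, we may therefore assume $\nabla d\Theta_p(p)=0$.

Let $\Psi(x,v)=\Theta_{Q(x)}^{-1}(e(x)v)$. As $\partial_v\Psi$ is complex linear, (\ref{SL}) reads
\[
-iv_t=(\partial_v\Psi)^{-1}\tau(u)=\Delta v+E_0(x,v)+E_1(x,v)\nabla v+E_2(x,v)(\nabla v,\nabla v).
\]
The terms $E_0,E_1$ contain an $x$-derivative of $\Psi$, so they are $O(w^4)$ with all derivatives. We have $E_0(x,0)=0$ because $Q$ is harmonic, and $E_2(x,0)=0$ because $\nabla d\Theta_p(p)=0$. The linear part of the right side is the linearized tension field $-\bH v$.
\end{proof}

By (\ref{moser}), $\|u-Q\|_{H^\sigma}\sim\|v\|_{H^\sigma}$ when $u$ is uniformly close to $Q$.

\subsection{Linear estimates}
Let $\mathcal I_k$, $k\ge0$, be the dyadic intervals of length $2^{-k}$ in $[0,\infty)$. For $\sigma\ge\frac12$ define
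\begin{align*}
\|v\|_{X_k^\sigma}^2&=\sum_{I\in\mathcal I_k}\sup_j\|w_jv\|^2_{L^2(I;H^{\sigma+1/2})},\\
\|F\|_{Y_k^\sigma}^2&=\inf_{F=\sum_jF_j}\sum_{I\in\mathcal I_k}\Big(\sum_j\|w_j^{-1}F_j\|_{L^2(I;H^{\sigma-1/2})}\Big)^2 .
\end{align*}
The first norm increases with $k$ and the second decreases. For a fixed $\delta\in(0,\frac12]$ let
\[
\|v\|_{X^\sigma}=\|v\|_{L_t^\infty H^\sigma}+\sup_k2^{-\delta k}\|v\|_{X_k^\sigma},\qquad
\|F\|_{Y^\sigma}=\inf_{F=\sum_kF^k}\sum_k2^{\delta k}\|F^k\|_{Y_k^\sigma}.
\]
In particular,
\begin{align}\label{center}
\|wv\|_{L_t^2H^{\sigma+1/2}}\le\|v\|_{X^\sigma},\qquad\|F\|_{Y^\sigma}\le\|w^{-1}F\|_{L_t^2H^{\sigma-1/2}}.
\end{align}

\begin{Proposition}\label{free}
The solution of $iv_t+\Delta v=F$, $v(0)=v_0$, satisfies
\begin{align}\label{lin}
\|v\|_{X^\sigma}\lesssim\|v_0\|_{H^\sigma}+\|F\|_{Y^\sigma}.
\end{align}
Moreover $v\in C([0,\infty);H^\sigma)$, and $e^{-it\Delta}v(t)$ converges in $H^\sigma$ as $t\to\infty$.
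\end{Proposition}

\begin{Proposition}\label{pert}
If $V\ge0$ and $Q$ is not exceptional, the same conclusions hold for $iv_t-\bH v=F$.
\end{Proposition}

In spectral statements we write $\CC^n=(\RR^{2n},J)$, complexify, and set $\Sigma=-iJ$. This is a constant Hermitian involution which commutes with $D$. The map $Q$ is exceptional exactly when
\begin{align}\label{eig}
\bH\phi=z\Sigma\phi,\qquad 0\ne\phi\in H^2,
\end{align}
has a solution for some $z\in\CC$. Let $R(z)=(-\Delta-z)^{-1}$. Then $R_0(z)=(-\Delta-z\Sigma)^{-1}$ equals $R(\pm z)$ on the eigenspace $\Sigma=\pm1$. For $\Im z>0$ put
\[
\cK(z)=w^{-1}WR_0(z)w=(w^{-1}Ww^{-1})(wR_0(z)w).
\]
The first factor is compact from $H^2$ to $L^2$. By Lemma \ref{res0}, $\cK$ extends to a continuous family of compact operators on $L^2$ for $\Im z\ge0$, and it continues holomorphically across $\RR\setminus\{\pm\rho^2\}$.

\begin{Proposition}\label{spec}
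Assume $V\ge0$.
\begin{itemize}
\item[(i)] For $\Im z\ge0$, the operator $1+\cK(z)$ fails to be invertible if and only if (\ref{eig}) has a solution.
\item[(ii)] If (\ref{eig}) has a solution, then $z$ is real and $\rho^2<|z|\le z_*$, where $z_*$ depends only on $d$, $\alpha$ and an upper bound for $w^{-2}(|\Omega|+|V|)$.
\end{itemize}
\end{Proposition}

\section{Proof of Theorem 1.1, Part I. Stability of non-exceptional maps}

We prove Proposition \ref{crit}. Replacing $J$ by $-J$ reverses time, so we take $t\ge0$. Fix
\[
\tfrac d2+1<s_0<s,\qquad\gamma=1-s_0/s,\qquad\delta=\gamma/4 .
\]

\subsection{Nonlinear estimates}

\begin{Lemma}\label{sum}
Let $\theta_j(t)\ge0$ satisfy
\[
\sum_j\theta_j(t)\le M,\qquad\sum_j|\theta_j(t)-\theta_j(t')|\le M|t-t'|^\gamma .
\]
If $\|w_j^{-1}F_j(t)\|_{H^{\sigma-1/2}}\le\theta_j(t)\|w_jv(t)\|_{H^{\sigma+1/2}}$ for all $j$ and a.e.\ $t$, then $\|\sum_jF_j\|_{Y^\sigma}\lesssim M\|v\|_{X^\sigma}$.
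\end{Lemma}
\begin{proof}
Let $t_k$ be the left endpoint of the interval of $\mathcal I_k$ which contains $t$. Put $\theta_j^0(t)=\theta_j(t_0)$, and $\theta_j^k(t)=\theta_j(t_k)-\theta_j(t_{k-1})$ for $k\ge1$. Then $\theta_j=\sum_k\theta_j^k$, each $\theta_j^k$ is constant on the intervals of $\mathcal I_k$, and $\sum_j|\theta_j^k|\le M2^{-\gamma k}$.

Define $F^k=\sum_j\theta_j^kF_j/\theta_j$, with $F_j/\theta_j=0$ where $\theta_j=0$. Then $\sum_kF^k=\sum_jF_j$, and
\[
2^{\delta k}\|F^k\|_{Y_k^\sigma}\le M2^{(\delta-\gamma)k}\|v\|_{X_k^\sigma}\le M2^{(2\delta-\gamma)k}\|v\|_{X^\sigma}.
\]
This is summable in $k$.
\end{proof}

\begin{Lemma}\label{nonl}
Suppose that $v$ and $v'$ both satisfy $\|v\|_{L_t^\infty H^s}+\|v_t\|_{L_t^\infty L^2}\lesssim\epsilon\ll1$. Then for $\sigma\ge\frac12$,
\[
\|F(v)\|_{Y^\sigma}\lesssim\epsilon\|v\|_{X^\sigma},\qquad\|F(v)-F(v')\|_{Y^{1/2}}\lesssim\epsilon\|v-v'\|_{X^{1/2}}.
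\]
\end{Lemma}
\begin{proof}
Let $\theta_j(t)=\|\tilde\chi_jv(t)\|_{H^{s_0}}^2$. By interpolation, $\|v(t)-v(t')\|_{H^{s_0}}\lesssim\epsilon|t-t'|^\gamma$. By (\ref{loc}) and Cauchy-Schwarz, $\theta_j$ satisfies the hypothesis of Lemma \ref{sum} with $M\lesssim\epsilon^2$.

Apply (\ref{moser}) with $U=(\tilde\chi_jv,\nabla(\tilde\chi_jv))$. Since $H^{s_0}\subset W^{1,\infty}$, we get
\begin{align}\label{Gl}
\|\chi_jG_l(x,v,\nabla v)\|_{H^{\sigma-1/2}}\lesssim\theta_j^{(l-1)/2}\|\tilde\chi_jv\|_{H^{\sigma+1/2}},\qquad l=2,3.
\end{align}
For $l=3$, Lemma \ref{sum} with $F_j=\chi_jG_3$ gives $\|G_3\|_{Y^\sigma}\lesssim\epsilon^2\|v\|_{X^\sigma}$. For $l=2$, multiply (\ref{Gl}) by $w(y_j)^3$, square, and sum in $j$. This gives $\|w^3G_2\|_{H^{\sigma-1/2}}\lesssim\epsilon\|wv\|_{H^{\sigma+1/2}}$, and (\ref{center}) applies.

For the difference, add to $\theta_j$ the corresponding quantity for $v'$. By the mean value theorem, (\ref{Gl}) then holds for $\sigma=\frac12$ with the difference of the two values of $G_l$ on the left and $v-v'$ on the right. We conclude as before.
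\end{proof}

\subsection{Global existence}
Let $\epsilon=C_0\|v_0\|_{H^s}$ with $C_0$ large, and
\[
\mathcal B=\{v:\|v\|_{X^s}+\|v_t\|_{L_t^\infty L^2}\le\epsilon\}.
\]
By weak lower semicontinuity of the norms, $\mathcal B$ is complete in the metric of $X^{1/2}$. For $v\in\mathcal B$, let $\tilde v$ solve $i\tilde v_t-\bH\tilde v=F(v)$ with $\tilde v(0)=v_0$. Proposition \ref{pert} and Lemma \ref{nonl} give $\|\tilde v\|_{X^s}\lesssim\|v_0\|_{H^s}+\epsilon^2$. As $s>2$, the equation gives the same bound for $\|\tilde v_t\|_{L_t^\infty L^2}$.

For small data, $v\mapsto\tilde v$ therefore maps $\mathcal B$ to itself. It is a contraction by the second estimate of Lemma \ref{nonl}. The fixed point is a global solution $v\in C([0,\infty);H^s)$, with $\|v\|_{X^s}\lesssim\|v_0\|_{H^s}$ and $F(v)\in Y^s$.

Let $v'\in C([0,T];H^s)$ be another solution with the same data. By a continuity argument we may assume $\|v'\|_{L_t^\infty H^s}\le2\epsilon$, and then the equation gives $\|v'_t\|_{L_t^\infty L^2}\lesssim\epsilon$. The function $\mathbf 1_{[0,T]}(v-v')$ lies in $L_t^\infty H^{1/2}\cap L_t^2H^1\subset X^{1/2}$. The difference estimate, with $\theta_j$ kept constant after time $T$, bounds its norm by $C\epsilon$ times itself. Hence $v'=v$.

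\begin{Remark}
Lemma \ref{nonl} is linear in the top norm. So if also $v_0\in H^{s'}$ for some $s'>s$, then $v\in X^{s'}$, provided $\epsilon_*$ is small in terms of $s'$. No smallness in $H^{s'}$ is needed.
\end{Remark}

\subsection{Convergence and scattering}
For $f\in H^s$ we have $e^{it\Delta}f\to0$ in $W^{1,\infty}$, by the dispersive estimates of \cite{AP} and density. So Proposition \ref{pert} gives $\|v(t)\|_{W^{1,\infty}}\to0$, which proves (\ref{conv}).

In $\RR^N$, write $e(x)v=\Re(B(x)v)$ with a bounded complex matrix $B$. Its derivatives are $O(w^4)$. By (\ref{moser}),
\[
\|u-Q-\Re(Bv)\|_{H^s}\lesssim\|v\|_{L^\infty}\|v\|_{H^s}\to0 .
\]
By (\ref{center}),
\[
(i\partial_t+\Delta)(Bv)=B(F(v)+Wv)+[\Delta,B]v\in Y^s .
\]
Proposition \ref{free} gives $f_+\in H^s$ with $Bv-e^{it\Delta}f_+\to0$ in $H^s$. This proves (\ref{scat}) and Proposition \ref{crit}.

\section{Proof of Theorem 1.1, Part II. The exceptional set}

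In this section $\cN=\RR^{2n}$ is as in Theorem \ref{T1}.

\subsection{Dependence on the boundary values}
The solvability of the Dirichlet problem is classical \cite{ACM}. We include the argument because we need analytic dependence. Let $\mathcal C^l=w^4C^{l,1/2}$, where the H\"older norms are taken uniformly over unit balls of $\HH^d$. Let $P\varphi$ be the componentwise harmonic extension of $\varphi$ to $\HH^d$.

\begin{Lemma}\label{Dir}
For each $\varphi\in C^\alpha$ there is a unique harmonic map $Q_\varphi$, continuous on the closed ball, with boundary value $\varphi$. It satisfies (\ref{adm}), and $\varphi\mapsto Q_\varphi-P\varphi$ is real analytic from $C^\alpha$ to $\mathcal C^2$.
\end{Lemma}
\begin{proof}
Convexity of the distance on $\cN$ gives, as in \cite{SY}, the distributional inequality
\begin{align}\label{subh}
\Delta\dist(u_1,u_2)\ge-|\tau(u_1)|-|\tau(u_2)|.
\end{align}
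Uniqueness follows from the maximum principle.

Since $\alpha<d-1$, the Poisson kernel $c\big((1-|x|^2)/|x-\theta|^2\big)^{d-1}$ gives $|P\varphi(x)-\varphi(x/|x|)|\lesssim(1-|x|)^\alpha\|\varphi\|_{C^\alpha}$. Hence $|\nabla^kP\varphi|\lesssim w^4\|\varphi\|_{C^\alpha}$ for $k\ge1$. With $\Gamma$ the Christoffel symbols of $\cN$, the map
\[
\mathcal T(\varphi,q)=\Delta q+\Gamma(Q)(\nabla Q,\nabla Q),\qquad Q=P\varphi+q,
\]
is therefore real analytic from $C^\alpha\times\mathcal C^2$ to $\mathcal C^0$.

By (\ref{hess}), $\Delta w^4\le-\alpha(d-1-\alpha)w^4$. This barrier and the Schauder estimates show that $\Delta:\mathcal C^2\to\mathcal C^0$ is an isomorphism. The operator $\partial_q\mathcal T-\Delta$ has first order and decaying coefficients, so it is compact. At a zero of $\mathcal T$, an element $\xi$ of the kernel of $\partial_q\mathcal T$ is a Jacobi field tending to zero. Then $|\xi|_g^2$ is subharmonic, so $\xi=0$. Thus the analytic implicit function theorem applies at every zero of $\mathcal T$.

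At such a zero, (\ref{subh}) and the barrier give $\dist(Q,P\varphi)\lesssim w^4$. So $Q(B(x,1))$ has diameter $O(w^4(x))$. Cheng's gradient estimate \cite{Ch} bounds $|dQ(x)|$ by a multiple of this diameter, and Schauder estimates then give $\|q\|_{\mathcal C^3}\le C(\|\varphi\|_{C^\alpha})$. Existence follows by the continuity method along $\lambda\varphi$, $0\le\lambda\le1$.
\end{proof}

Define
\[
\cE=\{\varphi\in C^\alpha:Q_\varphi\text{ is exceptional}\}.
\]
As $V\ge0$, Proposition \ref{crit} gives Theorem \ref{T1}(i). Constants are not in $\cE$, since $\Delta$ has no $L^2$ eigenvalues.

Parallel transport along the rays from $0\in\cN$ defines a global analytic unitary frame of $T\cN$. We use its pullback as the frame $e$. The coefficients of $W=W_\varphi$ are then polynomials in $\nabla Q_\varphi$ and $\nabla^2Q_\varphi$ without constant term, with coefficients analytic in $Q_\varphi$. By Lemma \ref{Dir},
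\begin{align}\label{anal}
\varphi\mapsto w^{-1}W_\varphi w^{-1}\in\mathcal L(H^2,L^2)\quad\text{is real analytic}.
\end{align}
Moreover, the number $z_*$ in Proposition \ref{spec} is locally bounded in $\varphi$.

Suppose that $\varphi_l\in\cE$ and $\varphi_l\to\varphi$. A subsequence of corresponding eigenvalues $z_l$ converges to some real $z$. Then $1+\cK_\varphi(z)$ is a norm limit of non-invertible operators, so it is not invertible. Hence $z$ is an eigenvalue for $\varphi$. In particular $|z|>\rho^2$, and $\cE$ is closed.

\subsection{Continuation of embedded eigenvalues}
Let $\lambda\mapsto\varphi_\lambda$ be real analytic on an open interval $I$, and let $S=\{\lambda\in I:\varphi_\lambda\in\cE\}$.

\begin{Lemma}\label{puis}
Every accumulation point of $S$ in $I$ is an interior point of $S$.
\end{Lemma}
\begin{proof}
After a translation and a reflection, we may assume that the point is $0$ and that $S$ contains a sequence $\lambda_l\downarrow0$. By the previous paragraph we may take real eigenvalues $z_l\to z_0$, with $|z_0|>\rho^2$.

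By (\ref{anal}), $\cK_{\varphi_\lambda}(z)$ extends to a holomorphic family of compact operators near $(0,z_0)\in\CC^2$. The Lyapunov-Schmidt reduction gives a holomorphic function $\mathcal D(\lambda,z)$ which vanishes exactly where $1+\cK_{\varphi_\lambda}(z)$ is not invertible. By Proposition \ref{spec},
\begin{align}\label{nozero}
\mathcal D(\lambda,z)\ne0\qquad\text{for }\lambda\in\RR,\ \Im z>0 .
\end{align}
In particular $\mathcal D(0,\cdot)\not\equiv0$. By the theorems of Weierstrass and Puiseux, the zero set of $\mathcal D$ is locally a finite union of branches
\[
\lambda=\zeta^p,\qquad z=z_0+\sum_{k\ge1}c_k\zeta^k .
\]
One branch contains infinitely many of the points $(\lambda_l,z_l)$. After multiplying $\zeta$ by a $p$-th root of unity, infinitely many of them have $\zeta>0$. Since the $z_l$ are real, all $c_k$ are real.

Suppose that $c_k\ne0$ for some $k$ not divisible by $p$, and take the least such $k$. At $\zeta=\varepsilon e^{\pm i\pi/p}$ the parameter $\lambda$ is real, and
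\[
\Im z=\pm c_k\varepsilon^k\sin(\pi k/p)+O(\varepsilon^{k+1}).
\]
One choice of sign contradicts (\ref{nozero}). So on this branch $z$ is a power series in $\lambda$ with real coefficients. By Proposition \ref{spec}(i), all small real $\lambda$ belong to $S$.
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{T1}.} By Lemma \ref{puis}, the set of accumulation points of $S$ is open and closed in $I$. It is therefore empty or equal to $I$, which proves (ii). Applying (ii) to $\lambda\mapsto\lambda\varphi$ gives the last assertion, and shows that $\cE$ has empty interior. \qed

\section{Resolvent estimates and proof of Theorem 1.2}

Assume $V\ge0$. By Lemma \ref{res0}, $\|wR(z)^{1/2}\|^2=\|wR(z)w\|$ stays bounded as $z\uparrow\rho^2$. Hence $\|wf\|^2\lesssim\|\nabla f\|^2-\rho^2\|f\|^2$. With the diamagnetic inequality this gives
\begin{align}\label{coer}
\langle\bH\phi,\phi\rangle\ge\rho^2\|\phi\|^2+c\|w\phi\|^2,\qquad\langle\bH\phi,\phi\rangle\sim\|\phi\|_{H^1}^2 .
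\end{align}
The imaginary part of $\bar z\langle(\bH-z\Sigma)\phi,\phi\rangle$ is $-\Im z\,\langle\bH\phi,\phi\rangle$. By the Lax-Milgram lemma, $\bH-z\Sigma:H^2\to L^2$ is invertible for $z\notin\RR$.

\begin{proof}[Proof of Proposition \ref{spec}]
Part (ii) follows from the last remark, (\ref{coer}), and Lemma \ref{high} below.

For (i), suppose first that $\phi$ solves (\ref{eig}). Since $\Delta$ has no eigenvalues,
\[
-R_0(z+i\eta)W\phi=\phi+i\eta R_0(z+i\eta)\Sigma\phi\to\phi\qquad(\eta\downarrow0).
\]
Thus $w^{-1}W\phi$ is a nonzero element of the kernel of $1+\cK(z)$.

Conversely, let $f+\cK(z)f=0$ with $f\ne0$. Put $\phi=R_0(z)wf$, taking the boundary value if $z$ is real. Then $w\phi\in H^2$, $wf=-W\phi$, $\phi\ne0$, and $\bH\phi=z\Sigma\phi$. If $z$ is not real, then $\phi\in H^2$, which is impossible.

Suppose $|z|\le\rho^2$. Let $z'\to z$ with $z'\in(-\rho^2,\rho^2)$, and put $\phi'=R_0(z')wf\in H^2$. Then $w\phi'\to w\phi$ in $H^2$, and $(\bH-z'\Sigma)\phi'=W(\phi'-\phi)$. By (\ref{coer}),
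\[
c\|w\phi'\|^2\le\|w^{-1}W(\phi'-\phi)\|\,\|w\phi'\|\to0,
\]
which contradicts $\phi\ne0$.

Suppose $z>\rho^2$; the case $z<-\rho^2$ is symmetric. We use Agmon's argument \cite{Ag}. Write $f=f_++f_-$ according to $\Sigma=\pm1$. The number $\langle\phi,wf\rangle=-\langle\phi,W\phi\rangle$ is real, and $R(-z)$ is bounded and self-adjoint. Hence
\[
\Im\langle R(z+i0)wf_+,wf_+\rangle=0 .
\]
So the spectral density $m(\mu)$ of $-\Delta$ at the vector $wf_+$ vanishes at $\mu=z$. It is nonnegative, and it is analytic near $z$ by Lemma \ref{res0}. Therefore $\int m(\mu)(\mu-z)^{-2}d\mu<\infty$. This means that $R(z+i\eta)wf_+$ stays bounded in $L^2$. Thus $\phi\in L^2$, and $\phi\in H^2$ by the equation.
\end{proof}

\begin{Lemma}\label{resH}
If $Q$ is not exceptional, then for each $\sigma\ge0$,
\[
\sup_{\Im z>0}\|w(\bH-z\Sigma)^{-1}w\|_{H^\sigma\to H^{\sigma+1}}<\infty .
\]
\end{Lemma}
\begin{proof}
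Let $\sigma=0$. For $|z|\ge z_*$ use Lemma \ref{high}. On the compact set $\{|z|\le z_*,\ \Im z\ge0\}$, the inverse of $1+\cK(z)$ is uniformly bounded by Proposition \ref{spec}. There we use
\[
(\bH-z\Sigma)^{-1}w=R_0(z)w(1+\cK(z))^{-1}.
\]
The case $\sigma=2k$ follows from the identity $(\bH-z\Sigma)(\Sigma\bH)^k=(\bH\Sigma)^k(\bH-z\Sigma)$ and the elliptic estimate
\[
\|w\phi\|_{H^{2k+1}}\lesssim\|w(\Sigma\bH)^k\phi\|_{H^1}+\|w\phi\|_{H^1}.
\]
Interpolation gives the remaining exponents.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
In an orthonormal frame of $\HH^2$ we have $dQ=(X,\pm JX)$. So
\[
V\xi=-\mathbf R(\xi,X)X-\mathbf R(\xi,JX)JX .
\]
By the K\"ahler symmetries of $\mathbf R$, the operator $V$ commutes with $J$. By the Bianchi identity, $-g(V\xi,\xi)$ is the bisectional curvature of $X$ and $\xi$, so $V\ge0$. In view of Proposition \ref{crit} and (\ref{coer}), it suffices to show that an $H^2$ solution of $\bH\phi=(\rho^2+k^2)\phi$ with $k>0$ vanishes. We follow Kato \cite{Ka1}.

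Use a frame which is parallel along the rays from $o$. Regard $f=(\sinh r)^\rho\phi$ as a function of $r$ with values in $L^2(\mathbb S^{d-1})$; in this proof norms refer to that space. Let $L=L(r)\ge0$ be the angular part of $-\Delta_A$. For $r\ge1$,
\begin{gather*}
\|f''+k^2f-Lf\|\lesssim e^{-\alpha r}\|f\|,\\
-\langle L'f,f\rangle=2\coth r\,\langle Lf,f\rangle+O(e^{-\alpha r})\|f\|\|L^{1/2}f\|,
\end{gather*}
where the last error comes from $\Omega$. For $m\ge0$ set $f_m=r^mf$ and
\[
\mathcal G_m=\|f_m'\|^2+\Big(k^2+\frac{m(m+1)}{r^2}\Big)\|f_m\|^2-\langle Lf_m,f_m\rangle .
\]
Differentiation gives, with an error uniform in $m$,
\begin{align*}
\frac{(r^2\mathcal G_m)'}{2r}={}&(2m+1)\|f_m'\|^2+k^2\|f_m\|^2+(r\coth r-1)\langle Lf_m,f_m\rangle\\
&+O(re^{-\alpha r})\|f_m\|\big(\|f_m'\|+\|L^{1/2}f_m\|\big).
\end{align*}
Thus $r^2\mathcal G_m$ is nondecreasing for $r\ge r_0$, with $r_0$ independent of $m$. In the same way $(r\mathcal G_0)'\ge c(\|f'\|^2+\|f\|^2)$ for $r\ge r_0$. Since $\mathcal G_0$ is integrable, $r\mathcal G_0\le0$ there, and so
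\[
-r\mathcal G_0(r)\ge c\int_r^\infty(\|f'\|^2+\|f\|^2)\ge c\|f(r)\|^2 .
\]
Now
\[
r^{-2m}\mathcal G_m=\mathcal G_0+\frac mr(\|f\|^2)'+\frac{m(2m+1)}{r^2}\|f\|^2 .
\]
If $f(r_1)\ne0$ for some $r_1\ge r_0$, then $\mathcal G_m(r_1)>0$ for a large $m$. Hence $\mathcal G_m>0$ on $[r_1,\infty)$. The last two displays then give $(\|f\|^2)'>0$ for large $r$, which contradicts $\phi\in L^2$. So $\phi$ has compact support, and it vanishes by unique continuation \cite{Ar}.
\end{proof}

\section{Morawetz estimates}

As in \cite{IS,Li}, we use a convex function with bounded gradient. Let
\[
a=\varrho_y+w_y^2,\qquad T=\nabla a\cdot D+\tfrac12\Delta a .
\]
The operator $T$ is skew-symmetric, and $|T\phi|\lesssim|D\phi|+|\phi|$.

\begin{Lemma}\label{mor}
For $\phi\in H^2$, uniformly in $y$,
\[
4\beta^2\|w_yD\phi\|^2\le\Re\langle-\Delta_A\phi,T\phi\rangle+C\|w_y\phi\|^2+C\int|\Omega||\phi||D\phi| .
\]
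\end{Lemma}
\begin{proof}
Integration by parts, with $[D_j,D_k]=\Omega_{jk}$, gives
\[
\Re\langle-\Delta_A\phi,T\phi\rangle=\int\nabla^2a(D\phi,\overline{D\phi})-\frac14\int(\Delta^2a)|\phi|^2+\Re\int\nabla^ka\,\Omega_{jk}\phi\cdot\overline{D^j\phi}.
\]
By (\ref{hess}) and $\beta<\frac14$,
\[
\nabla^2a=(1-2\beta w_y^2)(h-d\varrho_y\otimes d\varrho_y)+4\beta^2w_y^2\,d\varrho_y\otimes d\varrho_y\ge4\beta^2w_y^2h .
\]
Since $|d\varrho_y|^2=1-e^{-2\varrho_y}$, the trace $\Delta a$ is a polynomial in $w_y^2$ and $e^{-2\varrho_y}$. Hence $|\Delta^2a|\lesssim w_y^2$.
\end{proof}

\begin{Lemma}\label{high}
There is $z_*$, with the dependence stated in Proposition \ref{spec}, such that for all complex $z$ with $|z|\ge z_*$ and all $\phi\in H^2$,
\[
\|w\phi\|_{H^1}\lesssim\|w^{-1}(\bH-z\Sigma)\phi\| .
\]
\end{Lemma}
\begin{proof}
First let $f=(-\Delta_A-z)\phi$ with $|z|\ge1$, and put $m=\|wD\phi\|+|z|^{1/2}\|w\phi\|$. Pairing with $\phi$ gives
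\[
|\Im z|\,\|\phi\|^2\le|\langle f,\phi\rangle|,\qquad\|D\phi\|^2\le|z|\|\phi\|^2+|\langle f,\phi\rangle| .
\]
Since $T$ is skew-symmetric,
\[
|\Re\langle z\phi,T\phi\rangle|\le|\Im z|\,\|\phi\|\|T\phi\|\lesssim|z|^{1/2}|\langle f,\phi\rangle|\le m\|w^{-1}f\| .
\]
Lemma \ref{mor} with $y=o$ now yields $\|wD\phi\|^2\lesssim m(\|w^{-1}f\|+\|w\phi\|)$. Pairing the equation with $w^2\phi$ gives the same bound for $|z|\|w\phi\|^2$. Thus
\[
m\lesssim\|w^{-1}f\|+\|w\phi\| .
\]
Apply this with $\pm z$ on the eigenspaces $\Sigma=\pm1$, and use $\|w^{-1}V\phi\|\lesssim\|w\phi\|$. For large $|z|$ the term $\|w\phi\|$ is absorbed by $m$.
\end{proof}

\section{Smoothing estimates}

\begin{proof}[Proof of Proposition \ref{free}]
By Lemma \ref{wt} we may take $\sigma=\frac12$, and we drop the superscript. By density we may take $F=\sum_jF_j$ to be a finite sum of smooth compactly supported functions.

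{\bf Step 1. Short times.} Let $I$ have length at most $2$, and let $v$ solve the equation on $I$ and vanish at an endpoint. We claim that
\begin{align}\label{short}
m:=\|v\|_{L^\infty(I;H^{1/2})}+\sup_j\|w_jv\|_{L^2(I;H^1)}\lesssim\sum_j\|w_j^{-1}F_j\|_{L^2(I;L^2)}=:b .
\end{align}
Take $T$ as in Section 6, with $A=0$ and any center $y$. Then
\[
\frac d{dt}\|\Lambda^{1/2}v\|^2=2\Im\langle F,\Lambda v\rangle,\qquad
\Re\langle-\Delta v,Tv\rangle=\frac12\frac d{dt}\langle iv,Tv\rangle-\Re\langle F,Tv\rangle .
\]
The integrals over $I$ of $|\langle F,\Lambda v\rangle|$ and $|\langle F,Tv\rangle|$ are $O(mb)$. So the first identity gives $\|v\|^2_{L^\infty(I;H^{1/2})}\lesssim mb$. By duality and interpolation, $|\langle v,Tv\rangle|\lesssim\|v\|_{H^{1/2}}^2$. The second identity and Lemma \ref{mor} then give $\|w_yv\|^2_{L^2(I;H^1)}\lesssim mb$. This proves (\ref{short}).

{\bf Step 2. The inhomogeneous estimate.} Let $v_0=0$. For $t\in I\in\mathcal I_k$, split the Duhamel integral into the part over $I$ and the preceding interval, and the rest. The first part is bounded by (\ref{short}). In the second part $t-t'\ge2^{-k}$. By Lemma \ref{disp}, its contribution to $\sup_j\|w_jv(t)\|_{H^1}$ is at most
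\[
C\int_{t-t'\ge2^{-k}}(t-t')^{-1-\delta}\sum_j\|w_j^{-1}F_j(t')\|\,dt' .
\]
The inequalities of Young and Minkowski now give
\begin{align}\label{kk}
\|v\|_{X_k}\lesssim2^{\delta k}\|F\|_{Y_k}.
\end{align}
The same bound holds for the Duhamel integral over $t'>t$. Using (\ref{kk}) with index $\max(k,l)$ and the monotonicity of the norms, we obtain $\|v\|_{X_l}\lesssim2^{\delta(k+l)}\|F\|_{Y_k}$.

{\bf Step 3. Duality.} We have $|\int\langle\Lambda v,F\rangle dt|\lesssim\|v\|_{X_k}\|F\|_{Y_k}$. Conversely, these pairings control $\|v\|_{X_k}$, as one sees by choosing one index $j$ for each interval. So (\ref{kk}) and the $TT^*$ argument give
\[
\Big\|\int e^{-it\Delta}F\,dt\Big\|_{H^{1/2}}\lesssim2^{\delta k/2}\|F\|_{Y_k},\qquad
\|e^{it\Delta}v_0\|_{X_k}\lesssim2^{\delta k/2}\|v_0\|_{H^{1/2}} .
\]
Together with Step 2, this proves (\ref{lin}). Applying the first bound to $\mathbf 1_{[t_1,t_2]}F$ and using dominated convergence, we obtain the continuity and the convergence of $e^{-it\Delta}v(t)$.
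\end{proof}

\begin{proof}[Proof of Proposition \ref{pert}]
The operator $-J\bH$ is a bounded perturbation of $J\Delta_A$, so it generates a group on $L^2$ and on $H^2$. The group conserves $\langle\bH v,v\rangle$, and is thus bounded on $H^1$.

Let $Jv_t-\bH v=f\in C_c^\infty$ with $v(0)=0$. For $\Im z>0$, the transform $\hat v(z)=\int_0^\infty e^{izt}v\,dt$ satisfies $(\bH-z\Sigma)\hat v=-\hat f$. Apply Lemma \ref{resH} and Plancherel's theorem on the line $\Im z=\eta$, and let $\eta\downarrow0$. We get
\begin{align}\label{kato}
\|wv\|_{L_t^2H^{\sigma+1/2}}\lesssim\|w^{-1}f\|_{L_t^2H^{\sigma-1/2}} .
\end{align}
By density this holds whenever the right side is finite.

Now let $iv_t-\bH v=F$, and let $v^0$ solve $iv^0_t+\Delta v^0=F$ with the same data. Then $v-v^0$ solves the previous problem with $f=Wv^0$. By (\ref{kato}), (\ref{center}) and Proposition \ref{free},
\[
\|Wv\|_{Y^\sigma}\lesssim\|wv\|_{L_t^2H^{\sigma+1/2}}\lesssim\|v_0\|_{H^\sigma}+\|F\|_{Y^\sigma}.
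\]
It remains to apply Proposition \ref{free} to $iv_t+\Delta v=F+Wv$.
\end{proof}

\section{Proof of Theorem 1.3}

\subsection{The model target}
Let $\mu=15$ and
\begin{gather*}
\cN=\{(Z,\xi)\in\CC^3\times\CC:\ |Z|<1,\ |\xi|^2<(1-|Z|^2)^\mu\},\\
K=-\log(1-|Z|^2)-\mu^{-2}\log\Big(1-\frac{|\xi|^2}{(1-|Z|^2)^\mu}\Big).
\end{gather*}
The domain $\cN$ is star-shaped. Let $g$ be the metric $|X|^2=K_{i\bar j}X^i\bar X^j$. By Lemma \ref{curv}, it is complete and negatively pinched. We shall perturb $K$ on a compact set, keeping it invariant under complex conjugation, under $O(2)$ acting on $(Z_1,Z_2)$, and under the rotations
\[
\mathcal R_t(Z_1,Z_2,Z_3,\xi)=(Z_1,Z_2,e^{it}Z_3,e^{-it}\xi).
\]
The real slice $\cN_\RR$, with coordinates $(x_1,x_2,q,p)$, is then totally geodesic. For $U:\HH^2\to\cN_\RR$, the map $u(t)=\mathcal R_{10t}U$ solves (\ref{SL}) if and only if
\begin{align}\label{rel}
\tau(U)=10\,Y(U),\qquad Y=q\partial_q-p\partial_p .
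\end{align}

The plane $\Pi=\{q=p=0\}\subset\cN_\RR$ is totally geodesic, and is the Klein model of curvature $-1$. The reflections in $q$ and in $p$ are isometries of $g$. Hence the unit normals $n_q,n_p$ in these directions are parallel along $\Pi$. By Lemma \ref{curv}, they span with any vector of $T\Pi$ planes of curvature $-1$ and $-15$ respectively.

We write $(x_1,x_2)=a(\cos\vartheta,\sin\vartheta)$. We replace $(q,p)$ by $\eta=(|\partial_q|q,|\partial_p|p)$, where the lengths are taken at $(x_1,x_2,0,0)$. A map $U$ is called \emph{equivariant} if $\vartheta=2\theta$ and its profile $y=(a,\eta)$ depends only on $r$, where $z=\tanh(r/2)e^{i\theta}\in\HH^2$.

For $0<\lambda<1$, let $Q:\HH^2\to\Pi$ be the map which is $z\mapsto\lambda z^2$ in the Poincar\'e model of $\Pi$. It is harmonic, equivariant and smooth on the closed disk. Its profile is $a_0=2\lambda|z|^2/(1+\lambda^2|z|^4)$, with $a_0'>0$ for $r>0$. Moreover $Q^*g=b\,h$, where
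\[
b=\frac{4\lambda^2|z|^2(1-|z|^2)^2}{(1-\lambda^2|z|^4)^2}\ \nearrow\ \tanh^2r\qquad\text{as }\lambda\nearrow1 .
\]
The linearization of $\tau(U)-10Y(U)$ at $Q$ splits into three parts. It is minus the Jacobi operator on $Q^*T\Pi$, and on the coefficients of $n_q$ and $n_p$ it is
\[
L_q=\Delta-2b-10,\qquad L_p=\Delta-30b+10 .
\]

\subsection{An approximate eigenfunction}
Let $R\ge3$ be a large parameter. In the rest of this section, $C$ denotes absolute constants.

Let $P$ be the regular radial solution of $L_pP=0$ with $P(0)=1$. For $\lambda=1$ it is $\cosh^{-5}r$. Fix $\lambda=\lambda(R)<1$ so close to $1$ that $b\ge\frac14$ on $[1,R+1]$, and
\[
|P-\cosh^{-5}r|+|P'-(\cosh^{-5}r)'|\le\tfrac12\cosh^{-5}r\quad\text{on }[0,R+1].
\]

Let $S$ be the $H^1$ solution of $L_qS=0$ on $r>1$ with $S(1)=1$. It is radial, positive and decreasing. For $r\ge1$ we have $\frac{81}4-\frac92\coth r>12\ge2b+10$, so $e^{-9r/2}$ is a subsolution. By the maximum principle, $S(r)\ge S(r')e^{-9(r-r')/2}$ for $r\ge r'\ge1$. In particular $|S'|\le\frac92S$.

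Let $\chi:\RR\to[0,1]$ be a fixed smooth function with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put
\[
\hat q=e^{-R/4}\chi(r-1)S,\qquad\hat p=(1-\chi(r-R))P,\qquad\hat\eta=(\hat q,\hat p).
\]
Then $\hat\eta$ vanishes nowhere. The error $L_q\hat q$ is supported in $[1,2]$. There it is $O(e^{-R/4})$, while $\hat p\ge C^{-1}$. The error $L_p\hat p$ is supported in $[R,R+1]$. There it is $O(e^{-5R})$, while $\hat q\ge C^{-1}e^{-19R/4}$. Thus, pointwise,
\begin{align}\label{quasi}
|(L_q\hat q,L_p\hat p)|\le Ce^{-R/4}\,\mathbf 1_{[1,R+1]}\,|\hat\eta| .
\end{align}

\subsection{Approximate periodic solutions}
For an equivariant map $U$, consider the covector $E=g(\tau(U)-10Y(U),\cdot)$. Its $d\vartheta$ component vanishes by reflection symmetry.

\begin{Lemma}\label{fam}
For small $|\epsilon|$ there is a smooth family of equivariant maps $U_\epsilon$, with profiles $y_\epsilon=(a_\epsilon,\eta_\epsilon)$, such that:
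\begin{itemize}
\item[(a)] $U_0=Q$, and $U_\epsilon-Q\to0$ in every $H^k$ as $\epsilon\to0$;
\item[(b)] $a_\epsilon$ is even and $\eta_\epsilon$ is odd in $\epsilon$, and $\partial_\epsilon\eta_\epsilon|_{\epsilon=0}=\hat\eta$;
\item[(c)] $E=0$ for $r\notin[\frac34,R+\frac32]$, and $E(y_\epsilon')=0$ for all $r$.
\end{itemize}
\end{Lemma}
\begin{proof}
We first solve (\ref{rel}) on two regions, with equivariant Dirichlet data depending on $\epsilon$ and on $\nu\in\RR^2$.
\begin{itemize}
\item On $\{r\le1\}$ we take maps into $\{q=0\}$, with $y(1)=(a_0(1)+\nu_1,\epsilon\hat\eta(1))$.
\item On $\{r\ge R+1\}$ we take maps into $\{p=0\}$, with $U-Q\in H^3$ and $y(R+1)=(a_0(R+1)+\nu_2,\epsilon\hat\eta(R+1))$.
\end{itemize}
Both hypersurfaces are totally geodesic and tangent to $Y$. The linearized Dirichlet problems are invertible: the Jacobi operator and $-L_q$ are coercive, and $L_p$ has the positive solution $P$ on the closed inner disk. The implicit function theorem and elliptic regularity give solutions $y^{\rm in}$ and $y^{\rm out}$, smooth in $(\nu,\epsilon)$ with values in $Q+H^k$ for every $k$. By local uniqueness they are equivariant and have the parities in (b). Their $\epsilon$-derivative at $(\nu,\epsilon)=0$ is $(0,\hat\eta)$.

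Define $\eta$ for all $r$ by
\[
\eta=\epsilon\hat\eta+\chi(4-4r)(\eta^{\rm in}-\epsilon\hat\eta)+\chi(2r-2R-2)(\eta^{\rm out}-\epsilon\hat\eta).
\]
With this $\eta$, the condition $E(y')=0$ is a second order ODE for $a$ on $[\frac12,R+2]$. Its leading coefficient $g(\partial_a,y')$ is positive near $Q$. Solve it with the Cauchy data of $a^{\rm in}$ at $r=\frac12$, and require that it have the Cauchy data of $a^{\rm out}$ at $r=R+2$.

These are two equations for $\nu$. They are even in $\epsilon$ and hold at $(\nu,\epsilon)=0$. For $\epsilon=0$ the ODE is the harmonic map equation. So a nonzero vector in the kernel of the $\nu$-derivative would give a nonzero $H^2$ Jacobi field of $Q$ on $\HH^2$, which (\ref{coer}) excludes. Hence there is a smooth even solution $\nu(\epsilon)$. By ODE uniqueness, $a=a^{\rm in}$ on $[\frac12,\frac34]$ and $a=a^{\rm out}$ on $[R+\frac32,R+2]$. Gluing the three pieces proves the lemma.
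\end{proof}

\subsection{Correction of the metric}
We now change the metric so that every $U_\epsilon$ solves (\ref{rel}).

{\bf Step 1. The real slice.} We work over $\frac14\le r\le R+3$, and regard $\hat\eta$ as a function of $a=a_0(r)$. Let $(\zeta_1,\zeta_2)$ be the components of $\eta$ in the orthonormal basis $\hat\eta/|\hat\eta|$, $\hat\eta^\perp/|\hat\eta|$.

By Lemma \ref{fam}(b), $(a,\zeta_1)$ can replace $(r,\epsilon)$ as coordinates on the surface swept out by the curves $y_\epsilon$. This surface is a graph $\zeta_2=\ell(a,\zeta_1)$, where $\ell$ is odd in $\zeta_1$ and $\ell=O(\zeta_1^3)$. On it define
\[
f_i(a,\zeta_1)=\frac{\sinh r}{2a_\epsilon'}E(\partial_{\zeta_i}),\qquad\kappa(a,\zeta_1)=\frac2{a_\epsilon'\sinh r}.
\]
The functions $f_i$ are odd in $\zeta_1$, and $\kappa$ is even. For small $\zeta$ put
\[
\Phi=\int_0^{\zeta_1}(f_1+f_2\,\partial_{\zeta_1}\ell)\,d\zeta_1+f_2\cdot(\zeta_2-\ell),\qquad
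g^1=\Phi\,(\kappa\,da^2+\kappa^{-1}d\vartheta^2).
\]
On the graph we have $\partial_{\zeta_i}\Phi=f_i$. By Lemma \ref{fam}(c), $\Phi$ vanishes for $a$ near the ends of its interval, and we extend $g^1$ by zero in $a$.

Replacing $g$ by $g+g^1$ adds to the energy of an equivariant map $2\pi$ times
\[
\int2\Phi a'\,dr+\int\frac{\Phi}{2\kappa\sinh r}\,(\kappa a'\sinh r-2)^2\,dr .
\]
The second integral has zero first variation at $y_\epsilon$. Also $g^1(Y,\cdot)=0$. So for the new metric, the covector $E$ of $U_\epsilon$ becomes
\[
E-\frac2{\sinh r}(d\Phi\wedge da)(\,\cdot\,,y_\epsilon').
\]
This vanishes on $y_\epsilon'$ by Lemma \ref{fam}(c), and on $\partial_{\zeta_1},\partial_{\zeta_2}$ by the choice of $\Phi$. Hence $U_\epsilon$ solves (\ref{rel}) for the metric $g+g^1$.

By (\ref{quasi}), the quadratic part of $\Phi$ in $\zeta$ is at most $Ce^{-R/4}\frac{\sinh r}{2a_0'}|\zeta|^2$ in absolute value, and it is supported where $b\ge\frac14$. On $\Pi$ we have
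\[
\kappa\,da^2+\kappa^{-1}d\vartheta^2=\frac{2a_0'}{b\sinh r}\,g,
\]
because both sides pull back under $Q$ to $2a_0'h/\sinh r$. Therefore
\begin{align}\label{size}
|g^1|_g\le Ce^{-R/4}|\zeta|^2+O_R(|\zeta|^3).
\end{align}

{\bf Step 2. The K\"ahler potential.} By Whitney's theorem on even functions, $\Phi$ and $\kappa$ are smooth functions of $a$, $\zeta_1^2$ and $\zeta_1\zeta_2$. The $\zeta_i$ are linear combinations of $q$ and $p$, with real coefficients depending on $a$. Extend them to $\cN$ by the substitution
\[
x_l=\Re Z_l,\qquad q=Z_3,\qquad p=\bar\xi .
\]
Then $\mathcal R_t$ multiplies both $\zeta_i$ by $e^{it}$. Extend $\Phi$ and $\kappa$ by replacing $\zeta_1^2$ and $\zeta_1\zeta_2$ with $|\zeta_1|^2$ and $\Re(\zeta_1\bar\zeta_2)$. Write $g^1=\sum_{l,m\le2}g^1_{lm}dx_ldx_m$, and set
\[
k=2\sum_{l,m\le2}g^1_{lm}\,\Im Z_l\,\Im Z_m .
\]
The function $k$ is smooth near $\Pi$, is supported over a compact part of $\Pi$, and has the required symmetries. Its complex Hessian restricts to $g^1$ on $\cN_\RR$. It vanishes to fourth order on $\Pi$, and by (\ref{size}), $|\nabla^4k|_g\le Ce^{-R/4}$ on $\Pi$.

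Let $k_\sigma=\chi\big(2-\sigma^{-2}\dist(\cdot,\Pi)^2\big)k$. For small $\sigma>0$ this is a compactly supported function with the same symmetries. Taylor's formula gives
\[
\sum_{j\le4}\sup_{\cN}|\nabla^jk_\sigma|_g\le Ce^{-R/4}+O_R(\sigma).
\]
Choose first $R$ large and then $\sigma$ small. Then the K\"ahler metric with potential $K+k_\sigma$ is complete and negatively pinched.

For small $|\epsilon|$, the image of $U_\epsilon$ lies where $k_\sigma=k$. So $u_\epsilon(t)=\mathcal R_{10t}U_\epsilon$ solves (\ref{SL}) for this metric, and $Q=U_0$ is harmonic. The isometries $\mathcal R_t$ fix $\Pi$ pointwise, so $\dist(u_\epsilon(t,x),Q(x))$ does not depend on $t$. For $\epsilon\ne0$ it is nonzero at $x=o$, since $\hat\eta(0)\ne0$. With Lemma \ref{fam}(a), this proves Theorem \ref{T3}. \qed

\section{Appendix A}

We recall some harmonic analysis on $\HH^d$ from \cite{AP,APV}. Let $\Pi_\lambda$ be convolution with the spherical function $\psi_\lambda$. Then
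\[
m\big(\sqrt{-\Delta-\rho^2}\big)=c_d\int_0^\infty m(\lambda)\,\Pi_\lambda\,|\mathbf c(\lambda)|^{-2}d\lambda,
\]
where $|\mathbf c(\lambda)|^{-2}$ is $\lambda^2$ times a real analytic symbol of order $d-3$. Moreover $|\psi_\lambda(r)|\le e^{|\Im\lambda|r}\psi_0(r)$ and $\psi_0(r)\lesssim(1+r)e^{-\rho r}$. For radial $\kappa$ and $2<q<\infty$, the Kunze-Stein inequality \cite[Lemma 5.1]{APV} states that
\[
\|f*\kappa\|_{L^q}\lesssim\|f\|_{L^{q'}}\Big(\int_0^\infty\psi_0\,|\kappa|^{q/2}\sinh^{d-1}r\,dr\Big)^{2/q}.
\]
Take $q$ so close to $2$ that $w\in L^{2q/(q-2)}$. It follows that $w_y\Pi_\lambda w_{y'}$ is a bounded holomorphic $\mathcal L(L^2)$-valued function on a strip $|\Im\lambda|<c$, uniformly in $y,y'$. In particular, each of its derivatives is uniformly bounded on $\RR$.

\begin{Lemma}\label{res0}
Let $dE_\mu$ be the spectral measure of $-\Delta$. The density $w\frac{dE_\mu}{d\mu}w$ is real analytic for $\mu\ne\rho^2$. The operator $wR(z)w:L^2\to H^2$ extends continuously from each half-plane $\pm\Im z>0$ to its closure, and holomorphically across $\RR\setminus\{\rho^2\}$.
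\end{Lemma}
\begin{proof}
The density vanishes for $\mu<\rho^2$. For $\mu=\rho^2+\lambda^2$ it is a constant multiple of $\lambda^{-1}|\mathbf c(\lambda)|^{-2}w\Pi_\lambda w$. So it is locally H\"older continuous on $\RR$ and analytic away from $\rho^2$. The Plemelj-Privalov theorem gives the claims in $\mathcal L(L^2)$. The identity $(1-\Delta)R(z)=1+(1+z)R(z)$ and Lemma \ref{wt} give them in $\mathcal L(L^2,H^2)$.
\end{proof}

\begin{Lemma}\label{disp}
For $0<\delta\le\frac12$ and $t\ne0$, uniformly in $y$ and $y'$,
\[
\|w_ye^{it\Delta}w_{y'}\|_{L^2\to H^1}\lesssim|t|^{-1-\delta}.
\]
\end{Lemma}
\begin{proof}
By Lemma \ref{wt} it suffices to bound $w_y\Lambda e^{it\Delta}w_{y'}$ on $L^2$. Decompose it smoothly in $\lambda$. Up to a phase, the part $\lambda\lesssim1$ is $\int_0^\infty e^{-it\lambda^2}\lambda^2b(\lambda)d\lambda$, with $b$ smooth and compactly supported. One integration by parts and van der Corput's lemma bound it by $C\min(1,|t|^{-3/2})$.

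The part $\lambda\sim M\ge1$ is $O(M)$ by the spectral theorem. It is also $O(M^{d+1}(M|t|)^{-l})$ for every $l$, by $l$ integrations by parts. A geometric mean of the two bounds is $|t|^{-1-\delta}M^{-\delta+d(1+\delta)/l}$. For large $l$ this is summable over dyadic $M$.
\end{proof}

\section{Appendix B}

Negatively curved metrics on Thullen domains go back to Bland \cite{Bl}. We verify what is needed for the explicit metric of Section 8.

\begin{Lemma}\label{curv}
The metric $g$ is complete, and its sectional curvatures lie between two negative constants. Along $\Pi$, a vector of $T\Pi$ spans with $n_q$ a plane of curvature $-1$, and with $n_p$ a plane of curvature $-\mu$.
\end{Lemma}
\begin{proof}
Let $\varsigma=|\xi|^2(1-|Z|^2)^{-\mu}$. The metric dominates the complex hyperbolic metric in $Z$, and also a multiple of $d\varsigma^2/(1-\varsigma)^2$. So it is complete.

Automorphisms of the $Z$-ball lift to isometries which preserve $\varsigma$. Hence it suffices to compute at $Z=0$, and by continuity we may take $\xi=e^{Z_0}\ne0$. Put
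\[
x=2\Re Z_0,\qquad f(x)=-\mu^{-2}\log(1-e^x),\qquad m=\mu f' .
\]
Then $m'=m(1+\mu m)$, and
\[
K=f(x)+(1+m)|Z|^2+\tfrac12(1+m+\mu m')|Z|^4+O(|Z|^6).
\]
We use $-\mathbf R_{i\bar jk\bar l}=K_{i\bar jk\bar l}-K^{p\bar q}K_{ik\bar q}K_{\bar j\bar lp}$. In the normalized coordinate frame, with $a,b,c,e\in\{1,2,3\}$, the nonzero components are, up to symmetries,
\[
-\mathbf R_{0\bar00\bar0}=\mathsf A,\qquad-\mathbf R_{0\bar0a\bar b}=\mathsf B\delta_{ab},\qquad
-\mathbf R_{a\bar bc\bar e}=\mathsf C(\delta_{ab}\delta_{ce}+\delta_{ae}\delta_{cb}),
\]
where
\begin{gather*}
\mathsf A=\frac{(\log f'')''}{f''}=2\mu^2,\qquad
\mathsf B=\frac{(\log(1+m))''}{f''}=\frac{\mu(1+2\mu m+\mu m^2)}{(1+m)^2},\\
\mathsf C=\frac{1+m+\mu m+\mu^2m^2}{(1+m)^2}.
\end{gather*}
Since $\mathsf B\le\mu(1+2\mu m)/(1+m)$, we have $\mathsf B^2<2\mathsf A\mathsf C$. The inequality stays strict in the limit $m\to\infty$, where $(\mathsf A,\mathsf B,\mathsf C)\to\mu^2(2,1,1)$.

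For orthonormal $X,Y$, let $M=i(X\bar Y^T-Y\bar X^T)$, and let $M'$ be its block with indices $1,2,3$. Then $2\le|M|^2\le4$. The sectional curvature of the plane is $-\frac12$ times
\[
\mathsf AM_{00}^2+2\mathsf BM_{00}\operatorname{tr}M'+\mathsf C\big((\operatorname{tr}M')^2+|M'|^2\big)+2\mathsf B\sum_a|M_{0a}|^2 .
\]
The Hermitian matrix $M'$ has at most one positive and one negative eigenvalue, so $|M'|^2\ge(\operatorname{tr}M')^2$. As $\mathsf B^2<2\mathsf A\mathsf C$, the displayed quantity is positive. By compactness of $[0,\infty]$ and of the set of planes, it lies between two positive constants. At $m=0$ we have $\mathsf C=1$ and $\mathsf B=\mu$, which gives the last assertion.
\end{proof}

\end{document}
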